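\documentclass[final]{siamltex}
\usepackage{amsmath,amssymb}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bone}{\mathbf{1}}
\newcommand{\bth}{\boldsymbol{\theta}}
\newcommand{\bet}{\boldsymbol{\eta}}
\newcommand{\trc}{\mathrm{tr}}
\newcommand{\rk}{\mathrm{rank}}
\newcommand{\rng}[2]{#1{:}#2}

\title{Kronecker Powers and Tensor $p$-Norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When $p\geq 2$, semidefinite programming determines the maximum of $u^TAv$ over two
$\ell_p$ balls to within a constant factor. For an $n\times\cdots\times n$ tensor of order
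$d\geq 3$, the published polynomial-time guarantees are $n^{(d-2)/2}$ up to logarithms, while
the lower bounds that come from random tensors are only $n^{(d-2)/4}$. We close this gap for
$2\leq p\leq 4d/(d+2)$. In that range a fixed level of the sum-of-squares hierarchy estimates the
spectral $p$-norm of every tensor to within a factor $O(n^{(d-2)/4+\epsilon})$. No fixed level has
a smaller exponent, and neither does any polynomial-time algorithm if tensor PCA is hard below its
conjectured threshold. The exponent $(d-2)/2$ is improved for every $p<d$. The same bounds hold for
nuclear $p$-norms and for homogeneous polynomials on the $\ell_p$ ball. The proof compares both the
relaxation and the $p$-norm with the growth rate of the tensor's Kronecker powers. One of these
comparisons is a dimension-free inequality in which the exponent $4d/(d+2)$ is sharp.
\end{abstract}

\pagestyle{myheadings}
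\thispagestyle{plain}
\markboth{KRONECKER POWERS AND TENSOR $p$-NORMS}{KRONECKER POWERS AND TENSOR $p$-NORMS}

\section{Introduction}

For a matrix $A\in\RR^{n\times n}$ and $2\leq p\leq\infty$, consider the quantity
\begin{equation}\label{matnorm}
\max\left\{\, u^TAv \;:\; \|u\|_p\leq 1,\ \|v\|_p\leq 1 \,\right\}.
\end{equation}
It is the largest singular value if $p=2$. For larger $p$, a semidefinite program computes it up to a
constant factor \cite{nesterov}. Matrices also behave well under the Kronecker product:
\begin{equation}\label{matkron}
\|A\otimes A\|_2 \;=\; \|A\|_2^2 .
\end{equation}

Much less is known about the tensor analog of (\ref{matnorm}). If
$\cA\in\RR^{n_1\times\cdots\times n_d}$, then we write
\[
\cA\cdot(u_1,\ldots,u_d)\;=\;\sum_{\mathbf{i}}\cA(\mathbf{i})\,u_1(i_1)\cdots u_d(i_d)
\]
for its multilinear form. Given exponents $\bp=[p_1,\ldots,p_d]$, the {\em spectral $\bp$-norm} is
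\begin{equation}\label{pnorm}
\|\cA\|_{\bp}\;=\;\max\left\{\,\cA\cdot(u_1,\ldots,u_d)\;:\;\|u_k\|_{p_k}\leq 1,\ k=\rng{1}{d}\,\right\}.
\end{equation}
We abbreviate this to $\|\cA\|_p$ when all the exponents equal $p$. It is the largest
$\ell_p$ singular value in the sense of Lim \cite{lim}, and for $d\geq 3$ it is NP-hard to compute
\cite{hillar,hou}.

Suppose that $d\geq3$ is fixed and that $n_1=\cdots=n_d=n$. Polynomial-time algorithms that approximate
$\|\cA\|_p$ within $n^{(d-2)/2}$, or better by a power of $\log n$, are given in \cite{hlz,so} for $p=2$,
in \cite{khot} for $p=\infty$ and $d=3$, and in \cite{hou,guan} for $p>2$. They reduce the problem
to (\ref{matnorm}) at a cost of about $\sqrt n$ for each of $d-2$ modes. On the other side, random tensors
force the sum-of-squares hierarchy to lose a factor of about $n^{(d-2)/4}$ \cite{hkprss,potechin}.
Bhattiprolu, Ghosh, Guruswami, Lee, and Tulsiani \cite{bgglt} point out this quadratic gap on the sphere,
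and they reach the smaller exponent for polynomials with nonnegative coefficients. Polynomial savings are
also known for the $2\to q$ norm of a matrix \cite{tiegel}. The problem is to find the correct exponent
for an arbitrary tensor.

We solve it on an interval of values of $p$. Define
\begin{equation}\label{exponent}
p_\ast\;=\;\frac{4d}{d+2},\qquad
e(d,p)\;=\;\max\left\{\frac{d-2}{4},\; d\left(\frac12-\frac1p\right)\right\}.
\end{equation}
Our main result is that, for every $\epsilon>0$, the norm $\|\cA\|_p$ can be approximated in
deterministic polynomial time within a factor $O(n^{e(d,p)+\epsilon})$. If $2\leq p\leq p_\ast$, then
$e(d,p)=(d-2)/4$, which matches the lower bound. For $p_\ast<p<d$ we improve the exponent $(d-2)/2$ but
do not match the lower bound. For $p\geq d$, and hence for the cube, we obtain no improvement.
The algorithm returns a certified upper bound on the norm. It does not return vectors that attain it.

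The relaxation $\sigma_D(\cA)$ is defined in \S2. Although (\ref{matkron}) fails for tensors,
the Kronecker square determines a quantity $\kappa(\cA)$ that is multiplicative under powers, and we review this
in \S3. We bound $\kappa(\cA)$ by a spectral $\bp$-norm in \S4, and we bound $\sigma_D(\cA)$ by
$\kappa(\cA)$ in \S5. The approximation guarantees and their optimality are the subject of \S6.
Open problems are collected in \S7.

The third-order case shows how these pieces fit together. Here $p_\ast=12/5$, and we establish the chain
\begin{equation}\label{chain}
\|\cA\|_2\;\leq\;\sigma_D(\cA)\;\leq\;C\,n^{\epsilon}\,\kappa(\cA)\;\leq\;C'n^{\epsilon}\,\|\cA\|_{12/5},
\end{equation}
where $D$, $C$, and $C'$ depend only on $\epsilon$. Thus a relaxation designed for the sphere is, up to
$n^\epsilon$, never larger than the maximum over a slightly bigger ball. If $2\leq p\leq 12/5$, then
H\"older's inequality in each of the three modes gives
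\[
\|\cA\|_p\;\leq\; n^{3/2-3/p}\,\|\cA\|_2,\qquad
\|\cA\|_{12/5}\;\leq\; n^{3/p-5/4}\,\|\cA\|_p .
\]
The two powers of $n$ multiply to $n^{1/4}$ whatever the value of $p$. Therefore
$n^{3/2-3/p}\sigma_D(\cA)$ estimates $\|\cA\|_p$ within $O(n^{1/4+\epsilon})$. Nothing is wasted when
$\cA$ has independent standard Gaussian entries. In that case $\|\cA\|_2$ has order $n^{1/2}$, while the other three
quantities in (\ref{chain}) are $n^{3/4}$ up to arbitrarily small powers of $n$.

The following notation is used throughout. Tensors are real and are denoted by calligraphic letters, and
$\|\cA\|_F^2$ is the sum of the squared entries. The mode-$k$ unfolding $\cA_{(k)}$ is the matrix whose
rows are indexed by $i_k$. Its columns are ordered so that
\[
\cA\cdot(u_1,\ldots,u_d)\;=\;u_k^T\cA_{(k)}\,(u_d\otimes\cdots\otimes u_{k+1}\otimes u_{k-1}\otimes\cdots\otimes u_1).
\]
If $U_k\in\RR^{n_k\times t_k}$ for $k=\rng{1}{d}$, then $\cA\cdot(U_1,\ldots,U_d)$ is the
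$t_1\times\cdots\times t_d$ tensor whose multilinear form is
$(w_1,\ldots,w_d)\mapsto\cA\cdot(U_1w_1,\ldots,U_dw_d)$. The conjugate exponent of $p$ is $p'=p/(p-1)$.

\section{The Relaxation}

The sum-of-squares hierarchy replaces probability measures by linear functionals that are only required to be
nonnegative on squares of low degree. We collect the few facts about these functionals that are needed. See
\cite{barak} for background.

\subsection{Pseudo-Expectations}

Let $D$ be even. A {\em pseudo-expectation of degree $D$} on the unit sphere of $\RR^N$ is a linear functional
$\pE$ on the real polynomials in $x\in\RR^N$ of degree at most $D$ such that
\[
\pE\,1=1,\qquad \pE f^2\geq 0,\qquad \pE\left[(x^Tx-1)g\right]=0
\]
whenever $\deg f\leq D/2$ and $\deg g\leq D-2$. If $w$ is a vector of polynomials of degree at most $D/2$, then
$\pE\,ww^T$ is positive semidefinite. This gives the Cauchy--Schwarz inequality, and it gives
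\begin{equation}\label{opnorm}
\pE\,\|Mw\|_2^2\;\leq\;\|M\|_2^2\;\pE\,\|w\|_2^2
\end{equation}
for every matrix $M$.

We also use the functional $\pE\otimes\pE$, which acts on polynomials in two copies $x,x'$ of the variables by
$f(x)g(x')\mapsto(\pE f)(\pE g)$. Its moment matrix is the Kronecker square of the moment matrix of $\pE$. Hence it
is nonnegative on the square of any polynomial that has degree at most $D/2$ in each copy.

\medskip

\begin{lemma}\label{holder}
Suppose that $h\geq2$ is a power of two, that $m\leq h$, and that $f_1,\ldots,f_m$ have degree at most $D/h$. Then
\[
\left|\,\pE\,f_1\cdots f_m\right|\;\leq\;\prod_{i=1}^m\left(\pE f_i^{\,h}\right)^{1/h}.
\]
The same holds for $\pE\otimes\pE$ if the degree bound holds in each copy of the variables.
\end{lemma}

\medskip

\begin{proof}
By appending factors equal to $1$ we may take $m=h$. The case $h=2$ is the Cauchy--Schwarz inequality.
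For larger $h$ that inequality gives
\[
\left(\pE\,f_1\cdots f_h\right)^2\;\leq\;
\left(\pE\,f_1^2\cdots f_{h/2}^2\right)\left(\pE\,f_{h/2+1}^2\cdots f_h^2\right),
\]
and we apply the case $h/2$ to each factor.
\end{proof}

\subsection{The Bound $\sigma_D$}

The symmetric embedding of Ragnarsson and Van Loan \cite{rvl} turns the $d$ spheres in the definition of
$\|\cA\|_2$ into a single sphere. Hou and So \cite{hou} use the same embedding in their hardness proofs. Let
$N=n_1+\cdots+n_d$, and partition $x\in\RR^N$ into consecutive subvectors $u_k\in\RR^{n_k}$. By
\cite[Lemma 3.3]{rvl} there is a symmetric tensor $\mathbf{sym}(\cA)$ with
\[
\mathbf{sym}(\cA)\cdot(x,\ldots,x)\;=\;d!\;\cA\cdot(u_1,\ldots,u_d).
\]
For even $D\geq d$ we relax the maximization of this polynomial and rescale:
\begin{equation}\label{sigmadef}
\sigma_D(\cA)\;=\;\frac{d^{d/2}}{d!}\,\max_{\pE}\;\pE\left[\mathbf{sym}(\cA)\cdot(x,\ldots,x)\right]
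\;=\;d^{d/2}\,\max_{\pE}\;\pE\left[\cA\cdot(u_1,\ldots,u_d)\right].
\end{equation}
The maximum is over pseudo-expectations of degree $D$. Evaluation at a point with
$\|u_1\|_2=\cdots=\|u_d\|_2=d^{-1/2}$ is one such functional, and so
\begin{equation}\label{relax}
\|\cA\|_2\;\leq\;\sigma_D(\cA).
\end{equation}
Problem (\ref{sigmadef}) is a semidefinite program of size $N^{O(D)}$ whose variables lie in $[-1,1]$.
For fixed $D$ and rational $\cA$ it can be solved to any prescribed relative accuracy in polynomial time
\cite{gls,weitz}.

\section{Kronecker Powers}

The Kronecker product of two order-$d$ tensors is the order-$d$ tensor defined by
\[
(\cA\otimes\cB)\big((i_1,j_1),\ldots,(i_d,j_d)\big)\;=\;\cA(\mathbf{i})\,\cB(\mathbf{j}).
\]
We write $\cA^{\otimes m}$ for the $m$-fold product. Let $\|\cdot\|_{\CC}$ denote the largest modulus of the
multilinear form over {\em complex} vectors of unit 2-norm, and define
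\begin{equation}\label{kappadef}
\kappa(\cA)\;=\;\|\cA\otimes\cA\|_{\CC}^{1/2}.
\end{equation}

\subsection{The Kronecker Square}

A mode-$k$ argument of $\cA\otimes\cA$ is a matrix $X_k\in\CC^{n_k\times n_k}$, and its 2-norm as a vector is
$\|X_k\|_F$. With $a=\mathbf{vec}(\cA)$, the multilinear form of $\cA\otimes\cA$ is
\[
q_{\cA}(X_1,\ldots,X_d)\;=\;a^T(X_d\otimes\cdots\otimes X_1)\,a .
\]

\begin{lemma}\label{basic}
If each $U_k$ is real with orthonormal columns, then $\kappa(\cA\cdot(U_1,\ldots,U_d))\leq\kappa(\cA)$. Moreover,
\begin{equation}\label{frob}
\|\cA\|_F\;\leq\;(n_1\cdots n_d)^{1/4}\,\kappa(\cA).
\end{equation}
\end{lemma}
\begin{proof}
The first claim holds because $X\mapsto U_kXU_k^T$ preserves the Frobenius norm. The second follows from
$\|\cA\|_F^2=q_{\cA}(I,\ldots,I)$.
\end{proof}

\medskip

If $X=\sum_\alpha s_\alpha u_\alpha v_\alpha^*$ is the SVD of a square matrix, then we set
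\[
X^+=\sum_\alpha s_\alpha u_\alpha u_\alpha^*,\qquad X^-=\sum_\alpha s_\alpha v_\alpha v_\alpha^* .
\]
These matrices are positive semidefinite and have the same Frobenius norm as $X$.

\medskip

\begin{lemma}\label{reflect}
For all $X_1,\ldots,X_d$,
\begin{equation}\label{refl1}
|q_{\cA}(X_1,\ldots,X_d)|^2\;\leq\;q_{\cA}(X_1^+,\ldots,X_d^+)\;q_{\cA}(X_1^-,\ldots,X_d^-).
\end{equation}
If $W$ is Hermitian positive definite, then
\begin{equation}\label{refl2}
|\trc(WX)|^2\;\leq\;\trc(WX^+)\,\trc(WX^-),
\end{equation}
and equality holds only if $X$ is a scalar multiple of a positive semidefinite matrix.
\end{lemma}

\medskip

\begin{proof}
Since $\cA$ is real,
\[
q_{\cA}(u_1v_1^*,\ldots,u_dv_d^*)\;=\;\big(\cA\cdot(u_1,\ldots,u_d)\big)\;\overline{\cA\cdot(v_1,\ldots,v_d)}.
\]
Expand each $X_k$ by its SVD and apply the Cauchy--Schwarz inequality to obtain (\ref{refl1}). Likewise
$\trc(WX)=\sum_\alpha s_\alpha v_\alpha^*Wu_\alpha$ gives (\ref{refl2}). Equality in (\ref{refl2}) requires a
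scalar $c$ with $u_\alpha=cv_\alpha$ whenever $s_\alpha>0$, and then $X=cX^-$.
\end{proof}

\subsection{Multiplicativity}

Exact multiplicativity for a tensor paired with its conjugate is the subject of \cite{pairing}, and we claim no
novelty for the next theorem. A proof for real tensors is included to keep the paper self-contained. It combines
reflection positivity with the familiar fact that the symmetric subspace has polynomial dimension \cite{ckr,harrow}.

\medskip

\begin{theorem}\label{mult}
For every $m\geq1$ we have $\kappa(\cA^{\otimes m})=\kappa(\cA)^m$.
\end{theorem}

\medskip

\begin{proof}
We may assume that $\cA\neq0$. The claim is that $\|\cA^{\otimes 2m}\|_{\CC}=\kappa(\cA)^{2m}$. Kronecker products
of maximizers show that $\|\cdot\|_{\CC}$ is supermultiplicative, so only the upper bound needs proof.

Let $L\geq2$ and $\cT=\cA^{\otimes 2L}$. A mode-$k$ argument of $\cT$ is an array $Y_k$ with $2L$ indices, each
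ranging over $\rng{1}{n_k}$. Label their positions $1,\ldots,L,1',\ldots,L'$. Any division of the labels into an
ordered list of $L$ row labels and an ordered list of $L$ column labels unfolds the $Y_k$ into square matrices.
For every such division, $\cT\cdot(Y_1,\ldots,Y_d)$ is the value of $q_{\cB}$ at those matrices, where
$\cB=\cA^{\otimes L}$. We use the following divisions, in which $a<b$ and $j$ runs over the labels other than
$a$ and $b$:
\[
\begin{array}{lll}
S_0: & \mbox{rows } (1,\ldots,L), & \mbox{columns } (1',\ldots,L'),\\[3pt]
S_{ab}: & \mbox{rows } (a,a',\ldots,j,\ldots), & \mbox{columns } (b',b,\ldots,j',\ldots).
\end{array}
\]

Choose a finite set of Hermitian positive definite matrices $H$ that spans $\CC^{n_k\times n_k}$, and let $W_k$ be
the array with entries
\[
\sum_H H(i_1,i_{1'})\cdots H(i_L,i_{L'}).
\]
Under $S_0$ it unfolds to $\sum_H H^{\otimes L}$. Under $S_{ab}$ it unfolds to
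$\sum_H hh^*\otimes H^{\otimes(L-2)}$, where the vector $h$ lists the entries of $H$. Both matrices are positive
definite, the second because the vectors $h$ span. The inner product $\langle W_k,Y_k\rangle$ therefore has the form
$\trc(WX)$ of (\ref{refl2}) under each of our divisions.

Among the tuples of unit arrays with $|\cT\cdot(Y_1,\ldots,Y_d)|=\|\cT\|_{\CC}$, choose one that maximizes
\[
\Phi(Y)\;=\;\prod_{k=1}^d|\langle W_k,Y_k\rangle| .
\]
Fix one of our divisions and form the tuples $Y^+$ and $Y^-$ with respect to it. By (\ref{refl1}) they too attain
$\|\cT\|_{\CC}$. Hence $\Phi(Y)\geq\Phi(Y^\pm)>0$. On the other hand, (\ref{refl2}) gives
$\Phi(Y)^2\leq\Phi(Y^+)\Phi(Y^-)$. It follows that (\ref{refl2}) is an equality for every $k$. Scale each $Y_k$ by a
unimodular number so that $\langle W_k,Y_k\rangle>0$. Then $Y_k$ is positive semidefinite, and in particular
Hermitian, under $S_0$ and under every $S_{ab}$.

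Being Hermitian under $S_0$ means that $Y_k$ is conjugated when every label is exchanged with its primed partner.
Being Hermitian under $S_{ab}$ means that $Y_k$ is conjugated by the exchanges $a\leftrightarrow b'$,
$a'\leftrightarrow b$, and $j\leftrightarrow j'$. Composing the two shows that $Y_k$ is unchanged when the pair
$(a,a')$ is exchanged with the pair $(b,b')$. Thus $Y_k$ belongs to the $L$-th symmetric power of
$\CC^{n_k\times n_k}$, a space of dimension $\Delta_k\leq(L+1)^{n_k^2}$. By Schur's lemma \cite{harrow},
\[
Y_k\;=\;\Delta_k\int\langle X^{\otimes L},Y_k\rangle\,X^{\otimes L}\,dX,
\]
where $dX$ is the uniform probability measure on the matrices with $\|X\|_F=1$. The coefficient
$\langle X^{\otimes L},Y_k\rangle$ has modulus at most $1$, and
$\cT\cdot(X_1^{\otimes L},\ldots,X_d^{\otimes L})=q_{\cA}(X_1,\ldots,X_d)^L$. Therefore
$\|\cT\|_{\CC}\leq\Delta_1\cdots\Delta_d\,\kappa(\cA)^{2L}$. With $L=mt$ we obtain
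\[
\|\cA^{\otimes 2m}\|_{\CC}^{\,t}\;\leq\;\|\cA^{\otimes 2mt}\|_{\CC}\;\leq\;
(mt+1)^{n_1^2+\cdots+n_d^2}\,\kappa(\cA)^{2mt}.
\]
Take $t$-th roots and let $t\to\infty$.
\end{proof}

\section{A Dimension-Free Inequality}

We say that $\bp$ is {\em critical} if
\begin{equation}\label{critical}
2\leq p_k\leq 4\quad(k=\rng{1}{d}),\qquad \frac1{p_1}+\cdots+\frac1{p_d}\;=\;\frac{d+2}{4}.
\end{equation}
Two examples are $[p_\ast,\ldots,p_\ast]$ and $[4,\ldots,4,2,2]$. In this section we show that a critical
$\bp$-norm controls $\kappa$ with no dependence on the dimensions. For a positive semidefinite matrix $X$ and
$s>0$, put $|X|_s=(\trc\,X^s)^{1/s}$.

\subsection{A Gaussian Estimate}

Substituting random vectors in all modes but one is the usual way to bound a multilinear form from below
\cite{khot,hou}. We need a version that keeps track of the covariances.

\medskip

\begin{lemma}\label{gauss}
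Suppose that $2\leq p_k\leq4$ for $k=\rng{1}{d}$. Fix a mode $j$, let $X_k$ be real and positive semidefinite for
$k\neq j$, and set
\begin{equation}\label{Zdef}
Z_j\;=\;\cA_{(j)}\,(X_d\otimes\cdots\otimes X_{j+1}\otimes X_{j-1}\otimes\cdots\otimes X_1)\,\cA_{(j)}^T .
\end{equation}
Then
\[
|Z_j|_{p_j'/2}\;\leq\;16^{d-1}\,\|\cA\|_{\bp}^2\,\prod_{k\neq j}|X_k|_{p_k/2}.
\]
\end{lemma}
\begin{proof}
For $k\neq j$ let $g_k$ be independent centered Gaussian vectors with covariances $X_k$. Let $z$ be the vector obtained
by contracting $\cA$ with them, so that $\EE\,zz^T=Z_j$. Put $t=p_j'$. By duality,
\[
\|z\|_t\;\leq\;\|\cA\|_{\bp}\prod_{k\neq j}\|g_k\|_{p_k}.
\]
A standard Gaussian has $L^{p_k}$ norm at most $3^{1/4}$, and the function $s\mapsto s^{p_k/2}$ is convex. Hence
\[
\EE\,\|g_k\|_{p_k}^{p_k}\;\leq\;3^{p_k/4}\sum_iX_k(i,i)^{p_k/2}\;\leq\;3^{p_k/4}\,\trc\,X_k^{p_k/2}.
\]
Using independence and $t\leq p_k$, we get
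\begin{equation}\label{gup}
\left(\EE\,\|z\|_t^t\right)^{1/t}\;\leq\;3^{(d-1)/4}\,\|\cA\|_{\bp}\prod_{k\neq j}|X_k|_{p_k/2}^{1/2}.
\end{equation}

Each component $\zeta$ of $z$ is a polynomial of degree $d-1$ in Gaussian variables. By hypercontractivity
\cite[Chapter 5]{janson}, $\|\zeta\|_{L^4}\leq3^{(d-1)/2}\|\zeta\|_{L^2}$. Combined with
$\|\zeta\|_{L^2}\leq\|\zeta\|_{L^1}^{1/3}\|\zeta\|_{L^4}^{2/3}$, this gives
$\|\zeta\|_{L^2}\leq3^{d-1}\|\zeta\|_{L^t}$. Since $s\mapsto s^{t/2}$ is concave,
\begin{equation}\label{glow}
\trc\,Z_j^{t/2}\;\leq\;\sum_iZ_j(i,i)^{t/2}\;\leq\;3^{(d-1)t}\;\EE\,\|z\|_t^t .
\end{equation}
The lemma follows from (\ref{gup}), (\ref{glow}), and $3^{5/2}<16$.
\end{proof}

\subsection{The Critical Exponents}

The $d$ instances of Lemma \ref{gauss} can be combined at a maximizer of $q_{\cA}$, where each $Z_j$ is
proportional to $X_j$.

\medskip

\begin{theorem}\label{free}
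If $\bp$ is critical, then $\kappa(\cA)\leq 6^d\,\|\cA\|_{\bp}$.
\end{theorem}

\medskip

\begin{proof}
Assume that $\cA\neq0$. Let $\mu>0$ be the maximum of $q_{\cA}$ over real positive semidefinite matrices of Frobenius
norm at most $1$. By (\ref{refl1}), the value $\kappa(\cA)^2$ is attained at Hermitian positive semidefinite matrices.
Such a matrix satisfies $X\preceq X+\overline X=2\,\mathrm{Re}\,X$, and $q_{\cA}$ is monotone in each argument on the
positive semidefinite cones. Hence
\begin{equation}\label{realpart}
\kappa(\cA)^2\;\leq\;2^d\mu .
\end{equation}

Let $X_1,\ldots,X_d$ attain $\mu$, and define $Z_j$ by (\ref{Zdef}). Then $X_j$ maximizes $\trc(Z_jX)$ over the
positive semidefinite matrices with $\|X\|_F\leq1$. Since $Z_j$ is itself positive semidefinite, it follows that
$Z_j=\mu X_j$ and $|X_j|_2=1$. Lemma \ref{gauss} now reads
\[
\mu\,|X_j|_{p_j'/2}\;\leq\;16^{d-1}\,\|\cA\|_{\bp}^2\prod_{k\neq j}|X_k|_{p_k/2},\qquad j=\rng{1}{d}.
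\]
The numbers $w_j=2/p_j-1/2$ lie in $[0,1/2]$, and by (\ref{critical}) their sum is $1$. Raise the $j$-th inequality
to the power $w_j$ and multiply:
\begin{equation}\label{geomean}
\mu\;\leq\;16^{d-1}\,\|\cA\|_{\bp}^2\;\prod_{k=1}^d
\frac{|X_k|_{p_k/2}^{\,1-w_k}}{|X_k|_{p_k'/2}^{\,w_k}} .
\end{equation}
From $2/p_k=w_k+1/2$ and $2/p_k'=3/2-w_k$ we see that
\[
(1-w_k)\,\frac{2}{p_k}\;=\;w_k\,\frac{2}{p_k'}\;+\;(1-2w_k)\,\frac12 .
\]
H\"older's inequality, applied to the eigenvalues of $X_k$, therefore gives
\[
|X_k|_{p_k/2}^{\,1-w_k}\;\leq\;|X_k|_{p_k'/2}^{\,w_k}\;|X_k|_2^{\,1-2w_k}\;=\;|X_k|_{p_k'/2}^{\,w_k}.
\]
So the product in (\ref{geomean}) is at most $1$, and (\ref{realpart}) yields
$\kappa(\cA)^2\leq32^d\|\cA\|_{\bp}^2$.
\end{proof}

\medskip

Theorems \ref{mult} and \ref{free} show that $\|\cA^{\otimes m}\|_2\leq(6^d\|\cA\|_{p_\ast})^m$ for all $m$.
The exponent $p_\ast$ cannot be lowered. Let $\cG$ be an $n\times\cdots\times n$ tensor with independent
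standard Gaussian entries. With probability tending to $1$ we have $\|\cG\|_2=O(\sqrt n)$ \cite{tomioka}, and so
\begin{equation}\label{gnorm}
\|\cG\|_p\;=\;O\!\left(n^{d(1/2-1/p)+1/2}\right),\qquad 2\leq p\leq\infty.
\end{equation}
Meanwhile $\|\cG\otimes\cG\|_2^{1/2}\geq n^{-d/4}\|\cG\|_F$, which has order $n^{d/4}$. The ratio of this to
$\|\cG\|_p$ is unbounded if $2\leq p<p_\ast$.

\section{Bounding the Relaxation}

We next show that $\sigma_D(\cA)$ exceeds $\kappa(\cA)$ by at most a small power of the dimensions. The proof starts
from an inequality that involves only $\|\cA\|_F$. It then trades $\|\cA\|_F$ for $\kappa(\cA)$ in small steps,
one mode at a time. High pseudo-moments are a standard tool in the analysis of relaxations on the sphere
\cite{bks,bgglt,jwx}. Here we track how much of such a moment can lie in a subspace of given dimension.

\subsection{Moment Norms}

Let $y$ be a vector of $r$ polynomials of degree at most $\ell$. Let $h$ be a power of two, and suppose that $\pE$ has
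degree at least $2h\ell$. For $0\leq\theta\leq1/2$ define
\begin{equation}\label{nudef}
\nu_{\theta,h}(y)\;=\;\max_Q\left(\frac{\pE\,\|Qy^{\otimes h}\|_2^2}{\rk(Q)^{\theta}}\right)^{1/(2h)},
\end{equation}
where $Q$ ranges over the nonzero orthogonal projections on $\RR^{r^h}$.

\medskip

\begin{lemma}\label{nu}
The following hold whenever the degree of $\pE$ is large enough for both sides to be defined.
\begin{enumerate}
\item[{\rm(a)}] $\nu_{\theta,h}(y)\leq\nu_{\theta,2h}(y)$.
\item[{\rm(b)}] $\nu_{\theta,h}(y)^{2h}\;\leq\;\pE\,\|y\|_2^{2h}\;\leq\;r^{\theta h}\,\nu_{\theta,h}(y)^{2h}$.
\item[{\rm(c)}] If $m$ is a power of two and $V$ has orthonormal columns, then
$\nu_{\theta,h}(V^Ty^{\otimes m})\leq\nu_{\theta,mh}(y)^m$.
\end{enumerate}
\end{lemma}

\medskip

\begin{proof}
For (a), use the projection $Q\otimes Q$ and the inequality $\pE f^2\geq(\pE f)^2$. The first half of (b) follows from
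(\ref{opnorm}), and the second from the choice $Q=I$. For (c), note that $V^{\otimes h}Q(V^{\otimes h})^T$ is an
orthogonal projection with the same rank as $Q$.
\end{proof}

\medskip

\begin{definition}\label{adm}
Let $\beta\in[0,1/2]$, $\bth\in[0,1/2]^d$, and $\bet\in[0,\infty)^d$. The triple $(\beta,\bth,\bet)$ is
{\em admissible} if for every $\gamma>0$ there are a constant $C\geq1$ and a power of two $h\geq d$ such that
\begin{equation}\label{admineq}
\left|\,\pE\,\cA\cdot(y_1,\ldots,y_d)\right|\;\leq\;
C\,\kappa(\cA)^{1-2\beta}\,\|\cA\|_F^{2\beta}\,\prod_{k=1}^d r_k^{\eta_k+\gamma}\,\nu_{\theta_k,h}(y_k).
\end{equation}
This is required for all dimensions, all nonzero $\cA\in\RR^{r_1\times\cdots\times r_d}$, all $\ell\geq1$, all vectors
$y_k$ of $r_k$ polynomials of degree at most $\ell$, and all pseudo-expectations of degree at least $2h\ell$.
\end{definition}

\medskip

It matters that $C$ and $h$ do not depend on the tensor or on $\ell$, because we will apply (\ref{admineq}) to
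Kronecker powers. We write $\bone=[1,\ldots,1]$.

\medskip

\begin{lemma}\label{base}
The triple $(\frac12,\frac12\bone,\bet)$ is admissible for every $\bet\in[0,\infty)^d$.
\end{lemma}

\medskip

\begin{proof}
Let $h\geq d$ be a power of two, and put $v=\pE\,[y_d\otimes\cdots\otimes y_1]$. The left side of (\ref{admineq}) is at
most $\|\cA\|_F\|v\|_2$. Let $M_k=\pE\,[y_k^{\otimes h}(y_k^{\otimes h})^T]$. By Lemma \ref{holder},
\[
\|v\|_2^2\;=\;(\pE\otimes\pE)\prod_{k=1}^d y_k(x)^Ty_k(x')
\;\leq\;\prod_{k=1}^d\left((\pE\otimes\pE)\big(y_k(x)^Ty_k(x')\big)^{2h}\right)^{1/(2h)}
\;=\;\prod_{k=1}^d\|M_k\|_F^{1/h}.
\]
The matrix $M_k$ is positive semidefinite of order $r_k^h$. By (\ref{nudef}), the sum of its $i$ largest eigenvalues is
at most $i^{1/2}\nu_{1/2,h}(y_k)^{2h}$. Its $i$-th largest eigenvalue is therefore at most
$i^{-1/2}\nu_{1/2,h}(y_k)^{2h}$, and
\[
\|M_k\|_F^2\;\leq\;(1+h\ln r_k)\,\nu_{1/2,h}(y_k)^{4h}.
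\]
Thus $\|v\|_2\leq\prod_k(1+h\ln r_k)^{1/(4h)}\nu_{1/2,h}(y_k)$. Each logarithmic factor is at most a constant times
$r_k^\gamma$.
\end{proof}

\subsection{Changing One Mode}

The next lemma lowers the exponent $\theta_j$. The idea is to contract the tensor in all the other modes and to feed the
resulting vector back into mode $j$.

\medskip

\begin{lemma}\label{exchange}
Suppose that $(\beta,\bth,\bet)$ is admissible and that $\theta_j=\beta+\delta$ and $\eta_j=\delta$ for some $j$ and some
$\delta>0$. Then the triple remains admissible when $\theta_j$ is replaced by $\beta$ and $\eta_j$ is replaced by
$\delta/2$.
\end{lemma}

\medskip

\begin{proof}
We may take $j=1$. Write $\theta=\beta+\delta$. Fix $\gamma>0$, and let $C$ and $h$ be as in Definition \ref{adm} for the
given triple. Choose an integer $M\geq1$ with $2^{-M-1}\leq\gamma$, and put $h'=h^{M+1}$.

Let $\cA$ and $y_1,\ldots,y_d$ be given, and let $\pE$ have degree at least $2h'\ell$. By scaling we may assume that
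$\kappa(\cA)=1$. Set
\[
F=\|\cA\|_F,\qquad \rho=r_1\cdots r_d,\qquad
\Gamma=\prod_{k=2}^d r_k^{\eta_k+\gamma}\,\nu_{\theta_k,h'}(y_k).
\]
By (\ref{frob}) we have $F\leq\rho^{1/4}$.

{\em Splitting the first mode.} Take an orthonormal basis of $\RR^{r_1}$ that consists of left singular vectors of
$\cA_{(1)}$, ordered by decreasing singular value. Group together the vectors whose indices $i$ satisfy
$2^b\leq i<2^{b+1}$. There are at most $1+\log_2r_1$ groups. Let the columns of $U\in\RR^{r_1\times r}$ be one group,
so that $r\leq2^b$, and define
\[
\cB=\cA\cdot(U,I,\ldots,I),\qquad z=\cB_{(1)}\,(y_d\otimes\cdots\otimes y_2).
\]
The square of the $i$-th singular value is at most $F^2/i$. Hence
\begin{equation}\label{flat}
\|\cB_{(1)}\|_2^2\;\leq\;F^2/r .
\end{equation}
Also, $\cA\cdot(y_1,\ldots,y_d)$ is the sum of $z^T(U^Ty_1)$ over the groups. The entries of $z$ have degree at most
$(d-1)\ell\leq h\ell$. We will bound $\nu_{\theta,1}(z)$ in terms of
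\[
G\;=\;C\,(F^2/r)^{\beta}\,r^{\gamma}\,\Gamma .
\]

{\em A recursion for $z$.} Let $m$ be one of $1,h,\ldots,h^{M-1}$. Let $Q=VV^T$ attain the maximum that defines
$\nu_{\theta,m}(z)$, where $V$ has $R\leq r^m$ orthonormal columns. Consider the tensor
\[
\cC\;=\;\cB^{\otimes m}\cdot(V,I,\ldots,I),
\]
whose dimensions are $R,r_2^m,\ldots,r_d^m$. Lemma \ref{basic} and Theorem \ref{mult} give $\kappa(\cC)\leq1$. Up to the
order of its columns, $\cC_{(1)}$ equals $V^T(\cB_{(1)})^{\otimes m}$. So (\ref{flat}) gives
$\|\cC\|_F^2\leq R\,(F^2/r)^m$. Finally,
\[
\cC\cdot\left(V^Tz^{\otimes m},\,y_2^{\otimes m},\ldots,y_d^{\otimes m}\right)\;=\;\|Qz^{\otimes m}\|_2^2 .
\]
The arguments on the left have degree at most $mh\ell$, and $2h\cdot mh\ell\leq2h'\ell$. We may therefore apply
(\ref{admineq}) to $\cC$. (If $\cC=0$, then the bound below is trivial.) With parts (a) and (c) of Lemma \ref{nu}, the
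result is
\[
R^{\theta}\,\nu_{\theta,m}(z)^{2m}\;\leq\;
C\,R^{\beta}\,(F^2/r)^{m\beta}\;R^{\delta+\gamma}\,\nu_{\theta,mh}(z)^m\;\Gamma^m .
\]
The factor $R^\theta=R^{\beta+\delta}$ cancels. Since $R^\gamma\leq r^{m\gamma}$ and $C\geq1$, taking $m$-th roots
gives
\begin{equation}\label{recur}
\nu_{\theta,m}(z)^2\;\leq\;G\;\nu_{\theta,mh}(z),\qquad m=1,h,\ldots,h^{M-1}.
\end{equation}

{\em Solving the recursion.} A crude bound suffices at the last level. Let $m=h^M$, so that $mh=h'$. We use in turn
Lemma \ref{nu}(b), inequalities (\ref{opnorm}) and (\ref{flat}), Lemma \ref{holder}, and Lemma \ref{nu}(b) again:
\begin{eqnarray*}
\nu_{\theta,m}(z)^{2m}\;\leq\;\pE\,\|z\|_2^{2m}
&\leq&(F^2/r)^m\;\pE\prod_{k=2}^d\|y_k\|_2^{2m}\\
&\leq&(F^2/r)^m\prod_{k=2}^d\left(\pE\,\|y_k\|_2^{2h'}\right)^{1/h}\\
&\leq&(F^2/r)^m\prod_{k=2}^d r_k^{m/2}\,\nu_{\theta_k,h'}(y_k)^{2m}.
\end{eqnarray*}
Because $F^2/r\leq\rho^{1/2}$ and $0\leq\beta\leq1/2$, it follows that
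\[
\nu_{\theta,m}(z)\;\leq\;(F^2/r)^{1/2}\rho^{1/4}\,\Gamma\;\leq\;(F^2/r)^{1/2-\beta}\rho^{1/4}\,G\;\leq\;\rho^{1/2}\,G .
\]
Each use of (\ref{recur}) halves the exponent of $\rho$. After $M$ uses we reach
\begin{equation}\label{zbound}
\nu_{\theta,1}(z)\;\leq\;\rho^{\,2^{-M-1}}G\;\leq\;\rho^{\gamma}\,G .
\end{equation}

{\em Summing over the groups.} Both $z$ and $U^Ty_1$ have $r$ components. By the Cauchy--Schwarz inequality and
Lemma \ref{nu},
\[
\left|\,\pE\,z^T(U^Ty_1)\right|\;\leq\;
\left(r^{\theta/2}\,\nu_{\theta,1}(z)\right)\left(r^{\beta/2}\,\nu_{\beta,h'}(y_1)\right).
\]
Now $r^{\theta/2}r^{\beta/2}(F^2/r)^\beta=F^{2\beta}r^{\delta/2}$. So (\ref{zbound}) shows that the right side is at most
\[
C\,F^{2\beta}\,r_1^{\delta/2+\gamma}\,\rho^{\gamma}\,\nu_{\beta,h'}(y_1)\,\Gamma .
\]
The number of groups is at most a constant times $r_1^\gamma$. Adding their contributions gives (\ref{admineq}) for the
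new triple, with $3\gamma$ and $h'$ in place of $\gamma$ and $h$. Since $\gamma>0$ was arbitrary, the new triple is
admissible.
\end{proof}

\subsection{Changing All the Modes}

It remains to iterate. The point is that the exponents $\eta_k$ return to $\delta/2$ after each sweep through the modes,
so the losses do not accumulate.

\medskip

\begin{theorem}\label{sos}
For every $d$ and every $\gamma>0$ there are constants $C$ and $D$ such that
\[
\sigma_D(\cA)\;\leq\;C\,(n_1\cdots n_d)^{\gamma}\,\kappa(\cA)
\]
for all $\cA\in\RR^{n_1\times\cdots\times n_d}$.
\end{theorem}

\medskip

\begin{proof}
Choose an integer $s$ such that $\delta=1/(2s)\leq\gamma$. We claim that $(\beta,\beta\bone,\frac\delta2\bone)$ is
admissible for $\beta=\frac12,\frac12-\delta,\ldots,\delta,0$. The first case is Lemma \ref{base}. Suppose that the claim
holds for $\beta+\delta$. By (\ref{frob}),
\[
\kappa(\cA)^{1-2\beta-2\delta}\,\|\cA\|_F^{2\beta+2\delta}\;\leq\;
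\kappa(\cA)^{1-2\beta}\,\|\cA\|_F^{2\beta}\,(r_1\cdots r_d)^{\delta/2}.
\]
Hence $(\beta,(\beta+\delta)\bone,\delta\bone)$ is admissible. Applying Lemma \ref{exchange} for $j=\rng{1}{d}$ proves
the claim for $\beta$.

Now use (\ref{admineq}) for the triple $(0,\mathbf{0},\frac\delta2\bone)$, with $\gamma/2$ in place of $\gamma$. Take
$y_k$ to be the subvector $u_k$ of $x$, so that $\ell=1$, and put $D=2h$. By (\ref{opnorm}) and the sphere constraint,
\[
\nu_{0,h}(u_k)^{2h}\;\leq\;\pE\,\|u_k\|_2^{2h}\;\leq\;\pE\,\|x\|_2^{2h}\;=\;1 .
\]
The theorem follows from (\ref{sigmadef}).
\end{proof}

\medskip

Lemma \ref{exchange} is used $sd$ times, and each use raises $h$ to a power. For fixed $d$, the resulting degree $D$ is
doubly exponential in a power of $1/\gamma$. It does not depend on the dimensions.

\section{Approximating the $p$-Norms}

For exponents $\bq\in[2,\infty]^d$, our estimate of $\|\cA\|_{\bq}$ is
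\begin{equation}\label{estimate}
\sigma_{D,\bq}(\cA)\;=\;\left(\prod_{k=1}^d n_k^{1/2-1/q_k}\right)\sigma_D(\cA).
\end{equation}
A single semidefinite program thus serves for every $\bq$.

\subsection{Spectral Norms}

We can now prove the main result.

\medskip

\begin{theorem}\label{main}
For every $d\geq3$ and every $\gamma>0$ there are constants $C$ and $D$ with the following property. If
$\cA\in\RR^{n_1\times\cdots\times n_d}$, $\bq\in[2,\infty]^d$, and $\bp$ is critical, then
\[
\|\cA\|_{\bq}\;\leq\;\sigma_{D,\bq}(\cA)\;\leq\;
C\left(\prod_{k=1}^d n_k^{\,1/2-1/\max\{p_k,q_k\}+\gamma}\right)\|\cA\|_{\bq}.
\]
\end{theorem}
\begin{proof}
The first inequality follows from (\ref{relax}) and $\|u\|_2\leq n_k^{1/2-1/q_k}\|u\|_{q_k}$ for $u\in\RR^{n_k}$. For the
second, Theorems \ref{sos} and \ref{free} give
\[
\sigma_D(\cA)\;\leq\;6^dC\,(n_1\cdots n_d)^\gamma\,\|\cA\|_{\bp}.
\]
If $q_k\leq p_k$, then $\|u\|_{q_k}\leq n_k^{1/q_k-1/p_k}\|u\|_{p_k}$. Otherwise $\|u\|_{q_k}\leq\|u\|_{p_k}$. In both
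cases the exponent of $n_k$ is $1/q_k-1/\max\{p_k,q_k\}$, and so
\[
\|\cA\|_{\bp}\;\leq\;\left(\prod_{k=1}^d n_k^{\,1/q_k-1/\max\{p_k,q_k\}}\right)\|\cA\|_{\bq}.
\]
Substitute these two bounds into (\ref{estimate}).
\end{proof}

\medskip

\begin{corollary}\label{cubical}
Fix $d\geq3$ and $\epsilon>0$. For $n\times\cdots\times n$ tensors and $2\leq p\leq\infty$, the norm $\|\cA\|_p$ can be
approximated in deterministic polynomial time within a factor $O(n^{e(d,p)+\epsilon})$. If $\bq\in[2,4]^d$ and
$\sum_k1/q_k\geq(d+2)/4$, then $\|\cA\|_{\bq}$ can be approximated within $O(n^{(d-2)/4+\epsilon})$.
\end{corollary}

\medskip

\begin{proof}
Take $\gamma=\epsilon/d$. Every critical $\bp$ satisfies $\sum_k(1/2-1/p_k)=(d-2)/4$. For the first statement use
$\bp=p_\ast\bone$. For the second, increase the entries of $\bq$ toward $4$ until a critical vector is reached.
\end{proof}

\medskip

The table below compares the exponents in a few cases.
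\[
\begin{array}{cc|ccc}
d & p & \mbox{\cite{hou,guan}} & e(d,p) & \mbox{lower bound}\\ \hline
3 & 2<p\leq 12/5 & 1/2 & 1/4 & 1/4\\
4 & 2<p\leq 8/3 & 1 & 1/2 & 1/2\\
6 & 2<p\leq 3 & 2 & 1 & 1\\
10 & p=4 & 4 & 5/2 & 2
\end{array}
\]
The choice $\bq=[4,\ldots,4,2,2]$ is also worth noting. It corresponds to maximizing the 2-norm of a matrix that depends
multilinearly on $d-2$ vectors in $\ell_4$ balls. Theorem \ref{main} then gives the factor
$(n_1\cdots n_{d-2})^{1/4}$, up to an arbitrarily small power of $n_1\cdots n_d$.

\subsection{Polynomials and Nuclear Norms}

The {\em nuclear $p$-norm} of $\cB$ is the least value of $\sum_i|\lambda_i|$ over all expansions
\[
\cB\;=\;\sum_i\lambda_i\;u_1^{(i)}\circ\cdots\circ u_d^{(i)},\qquad\|u_k^{(i)}\|_p=1,
\]
where $\circ$ denotes the outer product. It is dual to $\|\cdot\|_p$. The guarantees for it in \cite{guan} also have
exponent $(d-2)/2$.

\medskip

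\begin{corollary}\label{others}
Fix $d\geq3$ and $\epsilon>0$, and let $2\leq p\leq\infty$. Each of the following can be approximated in deterministic
polynomial time within a factor $O(n^{e(d,p)+\epsilon})$:
\begin{enumerate}
\item[{\rm(a)}] the maximum of $|f|$ on the unit $\ell_p$ ball, where $f$ is a homogeneous polynomial of degree $d$ in
$n$ variables;
\item[{\rm(b)}] the nuclear $p$-norm of an $n\times\cdots\times n$ tensor of order $d$.
\end{enumerate}
\end{corollary}

\medskip

\begin{proof}
For (a), write $f(u)=\cA\cdot(u,\ldots,u)$ with $\cA$ symmetric. The polarization formula gives
$\max|f|\leq\|\cA\|_p\leq(d^d/d!)\max|f|$, so Corollary \ref{cubical} applies.

For (b), note that $\sigma_D$ is the support function of the compact convex set
\[
K\;=\;\left\{\,d^{d/2}\;\pE\,[u_1\circ\cdots\circ u_d]\,\right\}.
\]
This set is symmetric, as the substitution $u_1\mapsto-u_1$ shows. The norm dual to $\sigma_D$ is therefore
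$\min\{t\geq0:\cB\in tK\}$. It is computed by the semidefinite program in which the normalization $\pE\,1=1$ is dropped,
the tensor $d^{d/2}\,\pE\,[u_1\circ\cdots\circ u_d]$ is required to equal $\cB$, and $\pE\,1$ is minimized. Passing to
dual norms reverses both inequalities of Theorem \ref{main} and preserves the ratio between them.
\end{proof}

\subsection{Optimality}

Let $\cG$ again have independent standard Gaussian entries. We use the following lower bound, which is stated in
\cite[Theorem 1.4]{hkprss} and proved in full by Potechin and Rajendran \cite[Corollary 1.4]{potechin}. For fixed $D$ and
$\epsilon>0$, with probability tending to $1$ there is a pseudo-expectation of degree $D$ on the unit sphere of $\RR^n$
such that
\begin{equation}\label{pr}
\pE\,\cG\cdot(v,\ldots,v)\;\geq\;n^{d/4-\epsilon}.
\end{equation}

For general algorithms we use the {\em tensor PCA hypothesis}. It asserts that, for each $\epsilon>0$, no polynomial-time
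algorithm distinguishes $\cG$ from
\begin{equation}\label{spike}
\cG+\lambda\;v\circ\cdots\circ v,\qquad\lambda=n^{d/4-\epsilon},
\end{equation}
with probability tending to $1$, where $v$ is uniform on $\{\pm n^{-1/2}\}^n$. This is a conjecture. It is supported by
the low-degree analysis in \cite{kwb}.

\medskip

\begin{theorem}\label{optimal}
Fix $d\geq3$, $2\leq p\leq\infty$, and $0<\epsilon<(d-2)/4$.
\begin{enumerate}
\item[{\rm(a)}] For every fixed $D$, the supremum of $\sigma_{D,p\bone}(\cA)/\|\cA\|_p$ over nonzero
$n\times\cdots\times n$ tensors is $\Omega(n^{e(d,p)-\epsilon})$.
\item[{\rm(b)}] Under the tensor PCA hypothesis, no polynomial-time algorithm approximates $\|\cA\|_p$ within
$n^{(d-2)/4-2\epsilon}$.
\end{enumerate}
\end{theorem}

\medskip

\begin{proof}
The substitution $u_1=\cdots=u_d=v/\sqrt d$ turns the functional in (\ref{pr}) into one that is feasible for
(\ref{sigmadef}). Hence $\sigma_D(\cG)\geq n^{d/4-\epsilon}$, and by (\ref{gnorm}) the ratio in (a) is
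$\Omega(n^{(d-2)/4-\epsilon})$ for $\cA=\cG$. For a tensor with a single nonzero entry, (\ref{relax}) shows that the ratio
is at least $n^{d(1/2-1/p)}$. This proves (a).

For (b), evaluate the tensor (\ref{spike}) at $v/\|v\|_p$ in every mode. With probability tending to $1$, its $p$-norm is
at least $n^{d(1/2-1/p)}(\lambda-O(\sqrt n))$. This exceeds the bound (\ref{gnorm}) for $\cG$ by a factor
$\Omega(n^{(d-2)/4-\epsilon})$. An algorithm with the stated ratio would therefore tell the two distributions apart.
\end{proof}

\medskip

\noindent
Thus $e(d,p)$ is the exact exponent of the estimate (\ref{estimate}) in the limit of large fixed degree. For
$2\leq p\leq p_\ast$ it is also, under the tensor PCA hypothesis, the best exponent that is attainable in polynomial time.

\section{Conclusions}

The Kronecker square of a tensor lies, up to small powers of the dimension, between the sum-of-squares bound on the
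sphere and the spectral norm at the critical exponent $4d/(d+2)$. As a result, the worst-case approximation exponent for
spectral $p$-norms with $2\leq p\leq4d/(d+2)$ is the one exhibited by Gaussian tensors.

Three questions remain. Is $(d-2)/4$ also attainable for larger $p$, and in particular on the cube?
Theorem \ref{optimal}(a) shows that a rescaled bound for the sphere cannot achieve this. Can vectors that realize the
ratio be found in polynomial time? The proof of Theorem \ref{mult} passes through arbitrarily large Kronecker powers and
does not provide them. Finally, can the degree in Theorem \ref{sos} be reduced to a polynomial in $1/\gamma$?

\end{document}
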